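# The syntomic regulator for Milnor $K$-theory of function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a function field in $d$ variables over a $p$-adic field or a number field. The syntomic regulator sends $K^M_{d+1}(F)$ to the top de Rham cohomology of $F$. We prove that its image spans this space over $\mathbb Q_p$, for every $d$ and $p$ and with no assumption on the reduction. We also prove that, on a smooth projective variety of dimension $d$ with good reduction, every $p$-adic étale class of degree and weight $d+1$ becomes a finite $\mathbb Q_p$-linear combination of symbols on a dense open set. The proof computes the complex monodromy of a family of symbols and transfers the result to the $p$-adic side by means of a period map.

## 1. Introduction

Let $p$ be a prime, let $k$ be a subfield of $\mathbb Q_p$, and put $G=\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$. For a smooth $k$-variety $U$ of pure dimension $d$ put $V_U=H^d(U_{\overline{\mathbb Q}_p},\mathbb Q_p(d+1))$. Kummer classes and cup products give a map

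$$
r:\ \mathcal O(U)^{*\,\otimes(d+1)}\longrightarrow H^{d+1}(U_{\mathbb Q_p},\mathbb Q_p(d+1))\cong H^1(G,V_U). \tag{1.1}
$$

The Bloch–Kato exponential embeds $H^d_{\rm dR}(U)\otimes_k\mathbb Q_p$ in the target, and a branch of the $p$-adic logarithm determines a left inverse of it (see Section 2). Composing, we obtain

$$
\mathrm{reg}:\ \mathcal O(U)^{*\,\otimes(d+1)}\longrightarrow H^d_{\rm dR}(U)\otimes_k\mathbb Q_p. \tag{1.2}
$$

By the comparison of syntomic and étale Chern classes ([Bes1], [NN]), this is the syntomic regulator on symbols.

For $d=0$ the map (1.2) is the logarithm. Besser and de Jeu [BdJ] computed its analogue in higher weight, on symbols of special units, in terms of $p$-adic polylogarithms. For $d=1$ it is given by Coleman integrals [Bes1], or by Vologodsky integrals if the reduction is bad [Bes2]. Such formulas do not say how large the image is, and this is the question we study.

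For a proper variety over a local field the answer is delicate. Asakura [Asa] proved that the $p$-adic regulator on $K_2$ of a Tate curve over an abelian extension of $\mathbb Q_p$ is surjective. On the other hand, Asakura and Saito [AS] showed that the expected surjectivity fails for $K_1$ of generic surfaces. Over $\mathbb C$, de Jeu and Lewis [dJL] investigate the expectation that surjectivity of cycle class maps holds at the generic point. Our results establish a $p$-adic statement of this kind in weight $d+1$.

**Theorem 1.3.** *Every smooth $k$-variety of pure dimension $d\ge1$ contains a dense affine open subset $U$ such that the regulators of the symbols $\{f_0,\dots,f_d\}$, with $f_i\in\mathcal O(U)^*$, span $H^d_{\rm dR}(U)\otimes_k\mathbb Q_p$ over $\mathbb Q_p$.*

Passing to the limit over $U$ gives the result for fields.

**Theorem 1.4.** *Let $F$ be a finitely generated extension of $k$ of transcendence degree $d\geq 1$. Then*

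$$
\mathrm{reg}:\ K^M_{d+1}(F)\otimes\mathbb Q_p\longrightarrow\bigl(\Omega^d_{F/k}/\mathrm d\Omega^{d-1}_{F/k}\bigr)\otimes_k\mathbb Q_p
$$

*is surjective.*

For classes that come from a projective model we can work with (1.1) itself, so that no branch of the logarithm is involved.

**Theorem 1.5.** *Let $X$ be a smooth projective $k$-variety of pure dimension $d\ge1$. There is a dense affine open $U\subset X$ with the following properties.*

1. *The restriction to $U$ of every class in $\exp(H^d_{\rm dR}(X)\otimes_k\mathbb Q_p)$ is a $\mathbb Q_p$-linear combination of classes $r\{f_0,\dots,f_d\}$ with $f_i\in\mathcal O(U)^*$.*
2. *If $H^d(X_{\overline{\mathbb Q}_p},\mathbb Q_p)^G=0$, for instance if $X$ has potentially good reduction, the same holds for every class in $H^{d+1}(X_{\mathbb Q_p},\mathbb Q_p(d+1))$.*

**Remark 1.6.** Varieties need not be geometrically connected. The case $k=\mathbb Q_p$ therefore covers varieties over any finite extension of $\mathbb Q_p$, including those with transcendental moduli. The case $k=\mathbb Q$ covers varieties over a number field. There the symbols are global, and the target is the sum over all places above $p$.

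**Remark 1.7.** The norm residue theorem expresses a class modulo $p^n$ by symbols, but the open set and the number of symbols depend on $n$. It does not give a finite expression on one open set, as Theorems 1.3 and 1.5 do.

**Remark 1.8.** The coefficients are $p$-adic numbers, and the residues of our combinations are controlled only in cohomology. Thus Theorem 1.5 does not produce elements in the $K$-theory of $X$. We prove nothing in weights greater than $d+1$. In particular, our method does not reach the non-vanishing of $p$-adic regulators of number fields conjectured in [BBdJR].

The theorems above suggest the following statement. It also includes the classes outside the image of the exponential, which for $d=0$ are detected by the valuation.

**Conjecture 1.9.** *For $F$ as in Theorem 1.4, the map $K^M_{d+1}(F)\otimes\mathbb Q_p\to\varinjlim_U H^{d+1}(U_{\mathbb Q_p},\mathbb Q_p(d+1))$ is surjective, where $U$ runs through the smooth $k$-models of $F$.*

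Here is an outline of the proof. In Section 3 we remove $m$ moving hypersurfaces from the variety. This creates about $m^{d+1}$ symbols, while the cohomology has dimension $O(m^d)$. In Section 4 we let $d+1$ divisors pass through a point, and find that the monodromy translates the class of a symbol by a small simplex. In Section 5 we show that these simplices span the cohomology. In Section 6 we deduce that some linear combination of the translations is surjective, and that the Zariski closure of the $p$-adic regulator maps is stable under all of them. The theorems follow in Section 7.

The passage from complex monodromy to the Zariski closure of a $p$-adic period map is taken from Lawrence and Venkatesh [LV, §3]. The work of Shimizu [Shi] and Betts [Bet] makes it available for arbitrary reduction. The recovery of the cohomology of a variety from the monodromy of its hyperplane sections is in the spirit of Schnell [Sch], and our cells are the vanishing cells of Pham's simple pinches [Pha].

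**Notation.** For a family of closed subsets $Z_j$ and a set $A$ of indices, $Z_A$ is the intersection and $Z^A$ the union of the $Z_j$ with $j\in A$. In particular $Z_\emptyset$ is the ambient space. We fix a branch of the logarithm with $\log p\in\mathbb Q_p$, and an embedding $\mathbb Q_p\subset\mathbb C$. Singular homology and cohomology have complex coefficients, and $H^{\rm BM}_*$ is Borel–Moore homology. Étale cohomology is continuous étale cohomology.

## 2. Some $p$-adic Hodge theory

Let $V$ be a de Rham representation of $G$ with $\mathrm{Fil}^0D_{\rm dR}(V)=0$. Then $H^1(G,B^+_{\rm dR}\otimes V)=0$ by Tate's theorem. Hence every extension

$$
0\to V\to E\to\Xi\to0,
$$

with $G$ acting trivially on $\Xi$, is de Rham, and so potentially semistable [Ber].

The map $D_{\rm dR}(E)\to\Xi$ has two natural sections. The first is the inverse $\mathsf f$ of the isomorphism $\mathrm{Fil}^0D_{\rm dR}(E)\to\Xi$. For the second, note that all slopes of $D_{\rm pst}(V)$ are at most $-1$, by weak admissibility. So each $\xi\in\Xi$ has a unique $\varphi$-invariant lift $\mathsf e(\xi)\in D_{\rm pst}(E)$. By uniqueness it is fixed by $G$. Our branch of the logarithm embeds $B_{\rm st}$ in $B_{\rm dR}$, so we may view $\mathsf e(\xi)$ in $D_{\rm dR}(E)$. Put

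$$
\rho_E=\mathsf f-\mathsf e:\ \Xi\to D_{\rm dR}(V),\qquad \nu_E=N\circ\mathsf e:\ \Xi\to D_{\rm st}(V). \tag{2.1}
$$

For $\Xi=\mathbb Q_p$, the rule $[E]\mapsto\rho_E(1)$ is a linear map $\log_V:H^1(G,V)\to D_{\rm dR}(V)$, natural in $V$.

**Lemma 2.2.** *We have $\log_V\circ\exp=\mathrm{id}$. If $\nu_E(\xi)=0$, then the image of $\xi$ under the boundary map $\Xi\to H^1(G,V)$ is $\exp\rho_E(\xi)$.*

*Proof.* By definition [BK, §3], $\exp(x)$ is the class of $g\mapsto(g-1)b$, where $b\in B_{\rm cris}^{\varphi=1}\otimes V$ and $b-x\in B^+_{\rm dR}\otimes V$. Let $\tilde1$ be a lift of $1$ with this cocycle in the corresponding extension. Then $\mathsf e(1)=\tilde1-b$ and $\mathsf f(1)=\tilde1-b+x$, which gives the first claim.

For the second, lift $\xi$ to $\tilde\xi\in E$ and put $b=\tilde\xi-\mathsf e(\xi)$. If $\nu_E(\xi)=0$, then $b$ lies in $B_{\rm cris}^{\varphi=1}\otimes V$. Moreover $b-\rho_E(\xi)=\tilde\xi-\mathsf f(\xi)$ lies in $B^+_{\rm dR}\otimes V$. ∎

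Let $U$ be smooth of pure dimension $d$. Then $D_{\rm dR}(V_U)=H^d_{\rm dR}(U)\otimes_k\mathbb Q_p$, and $\mathrm{Fil}^0$ is the step $F^{d+1}=0$ of the Hodge filtration. Hodge–Tate weights and local duality show that

$$
H^0\bigl(G,H^{d+1}(U_{\overline{\mathbb Q}_p},\mathbb Q_p(d+1))\bigr)=H^2\bigl(G,H^{d-1}(U_{\overline{\mathbb Q}_p},\mathbb Q_p(d+1))\bigr)=0 .
$$

The Hochschild–Serre spectral sequence therefore gives the isomorphism in (1.1). We define $\mathrm{reg}=\log_{V_U}\circ\, r$.

We shall use two known results on families.

**Theorem 2.3.** *Let $S$ be a smooth variety over $\mathbb Q_p$.*

1. ([DLLZ, §3.2]) *Let $\pi:\mathcal D\to S$ be the complement of a relative strict normal crossings divisor in a smooth proper $S$-scheme. Then $R^i\pi_*\mathbb Q_p$ is a de Rham local system. The associated filtered bundle with connection is the relative de Rham cohomology, with its Hodge filtration and Gauss–Manin connection.*
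2. ([Shi], [Bet, Theorem 1.2]) *Let $\mathbb L$ be a de Rham local system on $S$ and let $s_0\in S(\mathbb Q_p)$. For all $s\in S(\mathbb Q_p)$ in a sufficiently small polydisc around $s_0$, parallel transport $D_{\rm dR}(\mathbb L_s)\to D_{\rm dR}(\mathbb L_{s_0})$ is induced by an isomorphism of $(\varphi,N,G)$-modules $D_{\rm pst}(\mathbb L_s)\to D_{\rm pst}(\mathbb L_{s_0})$.*

## 3. A family of symbols

Let $X$ be a smooth projective $k$-variety of pure dimension $d\ge1$. Let $Z$ be a union of smooth divisors $Z_1,\dots,Z_n$ that meet transversally. The $Z_j$ may be disconnected. Put

$$
\Lambda_0=\ker\Bigl(\mathbb Z^n\to\mathrm{Pic}(X),\quad (a_j)\mapsto\textstyle\sum a_jZ_j\Bigr),
$$

and let $u_j:\Lambda_0\to\mathbb Z$ be the $j$-th coordinate. We choose a homomorphism $\Lambda_0\to\mathcal O(X\setminus Z)^*$ that sends each element to a function with the corresponding divisor. We first arrange that there are enough units.

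**Lemma 3.1.** *After adding divisors to $Z$, we may assume that $X\setminus Z$ is affine and that the $u_j$ with $j\in A$ are linearly independent whenever $Z_A\neq\emptyset$.*

*Proof.* Choose a very ample line bundle $\mathcal M$ such that all $\mathcal M(Z_j)$ are very ample. Add $d+1$ general members of $|\mathcal M|$ and of each $|\mathcal M(Z_j)|$. By Bertini's theorem transversality is preserved, and the complement is now affine.

If $Z_A\ne\emptyset$, then $|A|\le d$, so each of these linear systems has an added member whose index is not in $A$. Hence every $Z_j$ with $j\in A$ is linearly equivalent to a combination of divisors with indices outside $A$. This says that $\Lambda_0\to\mathbb Z^A$ is surjective. ∎

From now on we assume the conclusion of Lemma 3.1. Let $\mathcal L=\mathcal M^{\otimes2}$ with $\mathcal M$ very ample, and let $m>d$. For $s=(l_1,\dots,l_m)$ in the affine space $\Gamma(X,\mathcal L)^m$, write $D_i$ for the divisor of $l_i$ and $D$ for the union of the $D_i$.

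Let $S$ be the open set of those $s$ for which all the $Z_j$ and $D_i$ are smooth divisors meeting transversally. It is non-empty and stable under permutations of the $l_i$, and $S(\mathbb C)$ is connected. The affine varieties $U_s=X\setminus(Z\cup D)$ form a family $\mathcal U\to S$.

Let $\Lambda_1\subset\mathbb Z^m$ consist of the vectors with sum zero, and let $v_i$ be its coordinates. A vector $(b_i)\in\Lambda_1$ gives the unit $\prod l_i^{b_i}$ on $\mathcal U$. Put

$$
\Lambda=\Lambda_0\oplus\Lambda_1,\qquad \Xi={\textstyle\bigwedge}^{d+1}\Lambda,\qquad T=\operatorname{Spec}k[\Lambda].
$$

We obtain a morphism $\iota:\mathcal U\to T$. We use the same letters for the scalar extensions of these lattices.

Extend $u_j$ and $v_i$ by zero to $\Lambda$. A *type* is a pair $(A,I)$ with $A\subset\{1,\dots,n\}$, $I\subset\{1,\dots,m\}$, $Z_A\neq\emptyset$ and $|A|+|I|=d+1$. It defines a linear form on $\Xi$,

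$$
w_{A,I}=\bigwedge_{j\in A}u_j\wedge\bigwedge_{i\in I}v_i .
$$

We have $\Xi=\bigoplus_c\Xi^c$, where $\Xi^c=\bigwedge^c\Lambda_0\otimes\bigwedge^{d+1-c}\Lambda_1$. The form $w_{A,I}$ vanishes on $\Xi^c$ unless $c=|A|$. For fixed $A$, Lemma 3.1 gives

$$
\dim\,\langle w_{A,I}\rangle_I=\binom{m-1}{d+1-|A|}. \tag{3.2}
$$

Let $E_s=H^{d+1}(T,U_s)(d+1)$ be the geometric cohomology of the mapping cone of $\iota|_{U_s}$, in any of the Betti, de Rham and $p$-adic theories. As $U_s$ is affine, there is an exact sequence

$$
0\to\overline V_s\to E_s\to\Xi\to0,\qquad \overline V_s=\operatorname{coker}\Bigl({\textstyle\bigwedge}^d\Lambda(1)\to H^d(U_s)(d+1)\Bigr). \tag{3.3}
$$

For $s\in S(k)$, the boundary map $\Xi\to H^1(G,\overline V_s)$ sends $f_0\wedge\dots\wedge f_d$ to the image of $r\{f_0,\dots,f_d\}$, up to a universal sign. This is the usual compatibility of the Hochschild–Serre spectral sequence with mapping cones [Jan, §9].

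In the same way, the Betti groups $E_s$ form a local system on $S(\mathbb C)$. Its extension class at $\xi\in\Xi$ is, up to sign, the image of $\iota^*\xi\in H^{d+1}(\mathcal U(\mathbb C))$ under the Leray map.

**Lemma 3.4.** *Over a dense open $S'\subset S$, the $p$-adic groups $E_s$ form a de Rham local system. Its associated bundle is formed by the de Rham groups $E_s$, with the Gauss–Manin connection and the Hodge filtration.*

*Proof.* Take $S'$ affine and extend $\iota$ to a closed immersion of $\mathcal U|_{S'}$ into $T'\times S'$, where $T'=T\times\mathbb A^q$. Let $\mathcal D\to S'$ be the deformation to the normal bundle of this immersion. It is smooth. Each fibre $\mathcal D_s$ contains the normal bundle of $U_s$ as a smooth divisor, with complement $T'\times\mathbb G_m$.

In the Gysin triangle, the residue map

$$
R\Gamma(T)\oplus R\Gamma(T)(-1)[-1]\to R\Gamma(U_s)(-1)[-1]
$$

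is $(0,\iota^*)$. Hence $H^{d+2}(\mathcal D_s)=H^{d+2}(T)\oplus H^{d+1}(T,U_s)(-1)$. The splitting is induced by the projection to $T'$ and the inclusion of $T'\times\{1\}$.

After shrinking $S'$, resolution of singularities provides a compactification of $\mathcal D$ as in Theorem 2.3(1). The lemma follows by taking a direct summand. ∎

## 4. Vanishing simplices

In this section and the next, varieties are identified with their complex points. By Poincaré duality,

$$
H^d(U_s)=H_d^{\rm BM}(U_s)=H_d(X,Z\cup D).
$$

Let $(A,I)$ be a type, and let $x$ be a point of $Z_A$ that lies on no other $Z_j$. Choose $s^*=(l_1,\dots,l_m)$ such that:

- $D_i$ passes through $x$ exactly when $i\in I$;
- any $d$ of the $d+1$ divisors through $x$ are smooth and transversal at $x$;
- away from $x$, all the divisors are smooth and transversal.

By Bertini's theorem, a general $s^*$ with $l_i(x)=0$ for $i\in I$ will do.

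For one $i\in I$, replace $l_i$ by $l_i+\epsilon l'$, where $l'(x)\ne0$ and $\epsilon$ runs through a small disc $\Delta$. This maps $\Delta\setminus\{0\}$ to $S$. In $X\times\Delta$ the $d+1$ divisors are transversal at $(x,0)$, so their local equations $x_0,\dots,x_d$ are coordinates there. By the second condition, all partial derivatives of $\epsilon$ are non-zero at this point. After multiplying the $x_j$ by units we therefore have

$$
\epsilon=x_0+\dots+x_d .
$$

**Definition 4.1.** For small $\epsilon>0$, the real simplex $\{x_j\ge0,\ \sum x_j=\epsilon\}$ defines a class in $H_d(X,Z^A\cup D^I)$. This class and its parallel transports along paths in $S$ are the *vanishing simplices* of type $(A,I)$ at $x$. For $s\in S$, we let $N_{A,I}\subset H^d(U_s)$ be the span of the images of all vanishing simplices of type $(A,I)$, for all $x$.

**Proposition 4.2.** *Let $\delta$ be a vanishing simplex of type $(A,I)$. Some element of $\pi_1(S,s)$ acts on $E_s$ by*

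$$
e\mapsto e\pm w_{A,I}(\bar e)\,\delta ,
$$

*where $\bar e$ is the image of $e$ in $\Xi$.*

*Proof.* The monodromy on $\Xi$ is trivial. By conjugation, it is therefore enough to treat the real simplex above and the loop around $0$ in $\Delta$.

Let $\mathcal U_\Delta$ be the complement of all the divisors in $X\times\Delta$, and let $U_-$ be its fibre over a small negative $\epsilon$. Since $X$ is proper and the divisors have relative normal crossings away from $(x,0)$, the groups $H^*(\mathcal U_\Delta,U_-)$ can be computed in a Milnor ball at $(x,0)$.

In that ball the total space has the homotopy type of the torus $(S^1)^{d+1}$. The fibre is the complement of $d+1$ hyperplanes in general position in $\mathbb C^d$, and its inclusion is equivalent to that of the $d$-skeleton of the torus [Hat]. So $H^*(\mathcal U_\Delta,U_-)$ is one-dimensional and concentrated in degree $d+1$. Evaluation on a small torus $\{|x_0|=\dots=|x_d|=\text{const}\}$ identifies it with $\mathbb C$.

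This evaluation factors through $H^{d+1}(\mathcal U_\Delta)$, and $H^{d+1}(U_-)=0$. The long exact sequence now gives two facts:

- $H^d(\mathcal U_\Delta)\to H^d(U_-)$ is surjective, so the loop acts trivially on $H^d(U_-)$;
- $H^{d+1}(\mathcal U_\Delta)$ is one-dimensional and is detected by the small torus.

The value of $\iota^*\xi$ on the torus is the determinant of the orders along the $d+1$ divisors, which is $\pm w_{A,I}(\xi)$. The real orthant $\Theta=\{x_0>0,\dots,x_d>0\}$ is a closed submanifold of $\mathcal U_\Delta$ that meets the torus once, transversally. Hence

$$
\iota^*\xi=\pm w_{A,I}(\xi)\,[\Theta].
$$

Over a small circle in $\Delta$, the cycle $\Theta$ restricts to the simplex $\delta$ in the fibre over the positive real point. So the image of $\iota^*\xi$ in $H^1(S^1,H^d(U_\epsilon))=H^d(U_\epsilon)$ is $\pm w_{A,I}(\xi)\delta$. By the description of the extension class in Section 3, this is the assertion. ∎

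## 5. The cutting up process

We now show that vanishing simplices account for all the homology. We begin with a formal remark.

**Lemma 5.1.** *Let $W$ be a variety with closed subvarieties $C_1,\dots,C_q$. For every $A\subset\{1,\dots,q\}$, including $A=\emptyset$, let $P_A\subset H^{\rm BM}_e(W\setminus C^A)$ be a subspace that maps onto $H^{\rm BM}_{e-|A|}(C_A)$ under the iterated boundary $\partial_A$. Then the images of the $P_A$ span $H_e^{\rm BM}(W\setminus\bigcup_j C_j)$.*

*Proof.* We use induction on $q$, the case $q=0$ being clear. With $C'=\bigcup_{j<q}C_j$ there is an exact sequence

$$
H_e^{\rm BM}(W\setminus C')\to H_e^{\rm BM}(W\setminus(C'\cup C_q))\to H_{e-1}^{\rm BM}(C_q\setminus C').
$$

By induction, the $P_A$ with $q\notin A$ span the first term, and the boundaries of the $P_A$ with $q\in A$ span the last. ∎

We recall three facts from Lefschetz theory [Lam]. Let $Y'$ be smooth, projective and connected, of dimension $b\ge1$, and let $C$ be a smooth member of a very ample linear system that has a member with an ordinary double point.

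- If $C_\infty$ is a general member, then $H_b(Y'\setminus C_\infty,C\setminus C_\infty)$ is spanned by Lefschetz thimbles.
- This group maps onto $H_b(Y',C)$, because $H_{b-2}(C_\infty,C\cap C_\infty)=0$.
- All thimbles are conjugate up to sign under the monodromy obtained by moving $C$, because the dual variety is irreducible.

Thus the conjugates of any one thimble span $H_b(Y',C)$.

Below we write $H_e(Y,D^J)$ for $H_e(Y,Y\cap D^J)$.

**Proposition 5.2.** *Let $Y$ be a connected component of $Z_A$, of dimension $e=d-|A|$, and let $J\subset\{1,\dots,m\}$ have at least $e+1$ elements. Then $H_e(Y,D^J)$ is spanned by the classes $\partial_A\delta$, where $\delta$ is a vanishing simplex at a point of $Y$, of a type $(A,I)$ with $I\subset J$.*

*Proof.* If $e=0$, then $\partial_A\delta$ is the class of the point $Y$, up to sign. Suppose that $e\ge1$ and, to fix the notation, that $1\in J$. We shall apply Lemma 5.1 to $W=Y\setminus D_1$ and the divisors $D_i$ with $i\in J\setminus\{1\}$.

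Let $J'\subset J\setminus\{1\}$ have $a\le e$ elements, and put $Y'=Y\cap D_{J'}$. Choose $I$ with $J'\cup\{1\}\subset I\subset J$ and $|I|=e+1$. Let $P\subset H_e(Y,D_1\cup D^{J'})$ consist of the classes whose image in $H_e(Y,D^I)$ is a combination of classes $\partial_A\delta$ of type $(A,I)$. It suffices to prove that

$$
\partial_{J'}P=H_{e-a}(Y',D_1). \tag{5.3}
$$

Both sides are local systems on $S$, so we may check this at any one point of $S$.

If $a=e$, then $Y'$ is finite. Given $y\in Y'$, let $l_1$ degenerate to a general section vanishing at $y$. The resulting vanishing simplex has iterated boundary $\pm y$, which proves (5.3).

Suppose $a<e$. Then $Y'$ is connected. By the facts recalled above, it is enough to find one Lefschetz thimble in $\partial_{J'}P$.

We use the following form of transport. Suppose we have a path in $\Gamma(X,\mathcal L)^m$, not necessarily in $S$, and a continuous family of compact cells in $Y$ with faces in the $D_i$. Suppose the divisors involved are smooth and transversal along the cells. Then the family of pairs is locally trivial near the cells, so the cells persist over a neighbourhood of the path. The complement of $S$ is a proper algebraic subset, so the path can be moved into $S$ within this neighbourhood. The classes of the perturbed cells at the two ends are then related by parallel transport.

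Choose a point $y\in Y$ on no further $Z_j$, and local coordinates $x_1,\dots,x_e$ on $Y$ at $y$ that are ratios of sections of $\mathcal M$ with a common denominator. Polynomials of degree at most two in the $x_i$ then define sections of $\mathcal L$. For a small $\epsilon>0$, consider the following configuration:

- the divisors indexed by $J'$ are $x_1=0,\dots,x_a=0$;
- those indexed by $I\setminus(J'\cup\{1\})$ are $x_{a+1}=0,\dots,x_e=0$;
- $D_1$ is $x_1+\dots+x_a+x_{a+1}^2+\dots+x_e^2=\epsilon$.

The real cell

$$
B=\{x_1,\dots,x_a\ge0,\quad x_1+\dots+x_a+x_{a+1}^2+\dots+x_e^2\le\epsilon\}
$$

defines a class in $H_e(Y,D_1\cup D^{J'})$. Its iterated boundary $\partial_{J'}B$ is the ball $x_{a+1}^2+\dots+x_e^2\le\epsilon$ in $Y'$. After a small perturbation into $S$, this ball is a Lefschetz thimble. It remains to show that $B$ lies in $P$.

The hyperplanes $x_i=0$ with $i>a$ cut $B$ into pieces, one for each choice of signs $\eta_{a+1},\dots,\eta_e$. Each piece is a cycle relative to $D^I$. For $0\le\tau\le1$ put

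$$
q_\tau=\sum_{i\le a}x_i+\sum_{i>a}\bigl((1-\tau)x_i^2+\tau\eta_ix_i\bigr).
$$

Move $D_1$ through the hypersurfaces $q_\tau=\epsilon$, and move the piece through the cells

$$
\{x_i\ge0\ \ (i\le a),\quad \eta_ix_i\ge0\ \ (i>a),\quad q_\tau\le\epsilon\}.
$$

On such a cell, $\partial q_\tau/\partial x_i\neq0$ wherever $x_i\ne0$, so the divisors remain transversal along it. For $\tau=1$ the cell is a linear simplex, which shrinks to $y$ as $\epsilon\to0$. After perturbation it is $\pm\partial_A\delta$ for a vanishing simplex $\delta$ of type $(A,I)$ at $y$.

Hence every piece is of the form $\pm\partial_A\delta$, and $B$ lies in $P$. ∎

Fix $s\in S$ and put $H=H_d(X,Z\cup D)$. Let $H_c$ be the sum of the images in $H$ of the groups $H_d(X,Z^A\cup D)$ with $|A|\le c$, and put $H_{-1}=0$.

**Corollary 5.4.** *There is a constant $\kappa$, independent of $m$, such that the following hold.*

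1. *$H_d=H$.*
2. *For $0\le c\le d$, the space $H_c/H_{c-1}$ is spanned by the $N_{A,I}$ with $|A|=c$, and has dimension at most $\kappa m^{d-c}$.*
3. *Every $N_{\emptyset,I}$ contains the image of $H^d(X)\to H^d(U_s)$.*

*Proof.* By Proposition 5.2 we can choose, inside the span of the vanishing simplices of the types $(A,I)$, a subspace $P_A\subset H_d(X,Z^A\cup D)$ that maps isomorphically onto $H_{d-|A|}(Z_A,D)$.

Apply Lemma 5.1 with $W=X\setminus D$, first to all the $Z_j$ and then to each subfamily of at most $c$ of them. We find that the $P_A$ span $H$, and that those with $|A|\le c$ span $H_c$. Also

$$
\dim H_e(Z_A,D)\le\sum_{|J|\le e}\dim H_{e-|J|}(Z_A\cap D_J)=O(m^e),\qquad e=d-|A|,
$$

because the Betti numbers of $Z_A\cap D_J$ depend only on $A$ and $|J|$. This proves (1) and (2).

For (3), apply Proposition 5.2 to the components of $X$, with $A=\emptyset$ and $J=I$. It shows that $N_{\emptyset,I}$ is the whole image of $H_d(X,D^I)$. ∎

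## 6. Regulators for generic elements

Let $\mathcal T\subset\operatorname{Hom}(\Xi,H)$ be the sum of the spaces $w_{A,I}\otimes N_{A,I}$ over all types. We need a standard observation from linear algebra.

**Lemma 6.1.** *Let $t$ and $t'$ be linear maps between two finite-dimensional complex vector spaces. If $\operatorname{rk}(t+\lambda t')\le\operatorname{rk}t$ for all $\lambda\in\mathbb C$, then $t'(\ker t)\subset\operatorname{im}t$.*

*Proof.* Let $t(y_1),\dots,t(y_b)$ be a basis of $\operatorname{im}t$, and suppose that $y\in\ker t$ has $t'(y)\notin\operatorname{im}t$. For small $\lambda\neq0$, the images of $y_1,\dots,y_b,\lambda^{-1}y$ under $t+\lambda t'$ are linearly independent. This contradicts the hypothesis. ∎

**Proposition 6.2.** *If $m$ is large enough, then $\mathcal T$ contains a surjective map $\Xi\to H$.*

*Proof.* Take $m$ so large that $\binom{m-1}{d+1-c}>\kappa m^{d-c}$ for $0\le c\le d$. The form $w_{A,I}$ is supported on $\Xi^{|A|}$, and $N_{A,I}\subset H_{|A|}$. It therefore suffices to find, for each $c$, a surjection in the image $\mathcal T_c$ of

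$$
\sum_{|A|=c}w_{A,I}\otimes N_{A,I}\longrightarrow\operatorname{Hom}(\Xi^c,H_c/H_{c-1}).
$$

Call a type $(A,I)$ with $|A|=c$ *good* if $w_{A,I}$ is non-zero on $\ker t$ for some $t\in\mathcal T_c$ of maximal rank. The same then holds for all $t$ in a dense Zariski open subset of $\mathcal T_c$. For such $t$, Lemma 6.1 applied to the maps in $w_{A,I}\otimes N_{A,I}$ shows that $\operatorname{im}t$ contains the image of $N_{A,I}$. By Corollary 5.4(2), we only have to prove that all types are good.

The kernel of any $t\in\mathcal T_c$ has codimension at most $\kappa m^{d-c}$. By (3.2) and the choice of $m$, for each $A$ some type $(A,I)$ is good.

Now permute the sections $l_i$. This does not change $U_s$, and the new point of $S$ can be joined to $s$ by a path. Parallel transport gives an automorphism of $H$ that preserves the filtration and permutes the $N_{A,I}$ according to the permutation of the indices. The induced automorphism of $\Xi$ permutes the $w_{A,I}$ in the same way, up to sign. Together they preserve $\mathcal T_c$. Hence the goodness of $(A,I)$ does not depend on $I$, and all types are good. ∎

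We now return to the $p$-adic situation. Choose $s_0\in S'(k)$ and use it as the base point. For $s\in S'(\mathbb Q_p)$, the extension (3.3) gives, by (2.1), maps

$$
\rho_s:\Xi\to D_{\rm dR}(\overline V_s),\qquad \nu_s:\Xi\to D_{\rm st}(\overline V_s).
$$

Let $\mathcal B\subset S'(\mathbb Q_p)$ be a small polydisc around $s_0$. For $s\in\mathcal B$, we use parallel transport to view $\rho_s$ as a $\mathbb Q_p$-point of the affine space $\mathbb H=\operatorname{Hom}(\Xi,D_{\rm dR}(\overline V_{s_0}))$. The comparison with singular cohomology gives a linear map $\mathcal T\to\mathbb H(\mathbb C)$.

**Proposition 6.3.** *If $\mathcal B$ is small enough, the following hold.*

1. *The map $s\mapsto\rho_s$ is analytic on $\mathcal B$, and $\ker\nu_s$ does not depend on $s\in\mathcal B$.*
2. *Let $\mathcal Z\subset\mathbb H$ be the Zariski closure of $\{\rho_s:s\in\mathcal B\cap S'(k)\}$. Then $\mathcal Z(\mathbb C)$ is stable under translation by $\mathcal T$.*

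*Proof.* Parallel transport respects (3.3) and is the identity on $\Xi$. By Lemma 3.4 and Theorem 2.3(2), it also respects $\varphi$ and $N$. So it carries $\mathsf e_s$ to $\mathsf e_{s_0}$ and $\nu_s$ to $\nu_{s_0}$.

On the other hand, $s\mapsto\mathsf f_s$ is an algebraic splitting of the de Rham bundle over $S'$. Let $\mathsf f(s)$ be its transport to $s_0$. Then $\mathsf f(s)$ is given by convergent power series over $\mathbb Q_p$, and

$$
\rho_s=\mathsf f(s)-\mathsf e_{s_0}.
$$

This proves (1).

Since $S'$ is open in an affine space, its $k$-points are dense in $\mathcal B$. Hence the ideal of $\mathcal Z+\mathsf e_{s_0}$ is the ideal of polynomial relations among the power series $\mathsf f(s)$. This remains true after extending scalars to $\mathbb C$.

Formal parallel transport depends only on the algebraic connection. So the same power series converge near $s_0$ in $S'(\mathbb C)$, where they express the algebraic section $\mathsf f$ in a flat frame of the Betti local system. Polynomial relations survive analytic continuation, and continuation along a loop composes $\mathsf f(s)$ with the monodromy of the loop or its inverse. Therefore $\mathcal Z(\mathbb C)+\mathsf e_{s_0}$ is stable under the monodromy group of $E_{s_0}$.

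The map $\pi_1(S'(\mathbb C))\to\pi_1(S(\mathbb C))$ is surjective. The transformation in Proposition 4.2 adds $\pm w_{A,I}\otimes\delta$ to every section of $E_{s_0}\to\Xi$. A Zariski closed set that is stable under translation by a vector is stable under all its complex multiples. These vectors span $\mathcal T$, which proves (2). ∎

## 7. Completion of the proofs

*Proof of Theorem 1.3.* Shrink the given variety so that it is affine, and choose a smooth projective compactification $X$ whose boundary $Z$ has strict normal crossings. Enlarge $Z$ as in Lemma 3.1, and take $m$ and a surjective $t\in\mathcal T$ as in Proposition 6.2.

For large $\lambda\in\mathbb C$ the map $\rho_{s_0}+\lambda t$ is surjective, and by Proposition 6.3 it lies in $\mathcal Z(\mathbb C)$. Surjectivity is a Zariski open condition. So there is an $s\in\mathcal B\cap S'(k)$ for which $\rho_s$ is surjective.

Put $U=U_s$. Up to sign, $\rho_s(f_0\wedge\dots\wedge f_d)$ is the image of $\mathrm{reg}\{f_0,\dots,f_d\}$ in $D_{\rm dR}(\overline V_s)$. The kernel of $D_{\rm dR}(V_U)\to D_{\rm dR}(\overline V_s)$ is the image of $\bigwedge^d\Lambda\otimes D_{\rm dR}(\mathbb Q_p(1))$. By the naturality of $\log_V$, and because $\log(1+p)\ne0$, this kernel is spanned by the elements $\mathrm{reg}\{1+p,f_1,\dots,f_d\}$. Hence the regulators of symbols span $D_{\rm dR}(V_U)$. ∎

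*Proof of Theorem 1.4.* The space $\Omega^d_{F/k}/\mathrm d\Omega^{d-1}_{F/k}$ is the direct limit of the spaces $H^d_{\rm dR}(U)$ over the smooth affine models $U$ of $F$. By Theorem 1.3, the models on which the regulators of symbols span are cofinal. ∎

*Proof of Theorem 1.5.* Start with the given $X$ and the empty divisor, and enlarge the divisor as in Lemma 3.1. Put $\Xi'=\Xi^0\cap\ker\nu_s$. By Proposition 6.3(1), this $\mathbb Q_p$-space does not depend on $s\in\mathcal B$. We have

$$
\dim\Xi'\ \ge\ \binom{m-1}{d+1}-\dim\overline V_s ,
$$

and $\dim\overline V_s=O(m^d)$ by Corollary 5.4. So for large $m$ we have $\dim\Xi'>\dim\overline V_s$.

Choose $s\in\mathcal B\cap S'(k)$ such that $\rho_s|_{\Xi'}$ has the largest possible rank. No point of $\mathcal Z(\mathbb C)$ has a restriction to $\Xi'$ of larger rank. The kernel of $\rho_s|_{\Xi'}$ is non-zero, and the forms $w_{\emptyset,I}$ span the dual of $\Xi^0$. So some $w_{\emptyset,I}$ does not vanish on this kernel.

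By Proposition 6.3(2) and Lemma 6.1, the space $\rho_s(\Xi')\otimes\mathbb C$ contains the image of $N_{\emptyset,I}$. By Corollary 5.4(3), it then contains the image of $H^d(X)$. Classes restricted from $X$ are horizontal. Therefore $\rho_s(\Xi')$ contains the image of $H^d_{\rm dR}(X)\otimes_k\mathbb Q_p$ in $D_{\rm dR}(\overline V_s)$.

Put $U=U_s$ and let $\omega\in H^d_{\rm dR}(X)\otimes_k\mathbb Q_p$. Choose $\xi\in\Xi'$ such that $\rho_s(\xi)$ is the image of $\omega$. As $\nu_s(\xi)=0$, Lemma 2.2 shows that $\exp(\omega)|_U$ and $\pm r(\xi)$ have the same image in $H^1(G,\overline V_s)$.

The kernel of $V_U\to\overline V_s$ is a quotient of $\bigwedge^d\Lambda\otimes\mathbb Q_p(1)$, and the quotient map splits. So the difference of the two classes comes from $\bigwedge^d\Lambda\otimes H^1(G,\mathbb Q_p(1))$. Since $H^1(G,\mathbb Q_p(1))$ is spanned by the Kummer classes of $p$ and $1+p$, this difference is also a combination of symbols. This proves (1).

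For (2), the map $\exp$ is injective by Lemma 2.2, so its image has dimension $\dim V_X$. We have $H^0(G,V_X)=0$, and $H^2(G,V_X)$ is dual to $H^d(X_{\overline{\mathbb Q}_p},\mathbb Q_p)^G$. If the latter vanishes, Tate's Euler characteristic formula gives $\dim H^1(G,V_X)=\dim V_X$. Then $\exp$ is bijective and (1) applies to every class. Finally, if $X$ has potentially good reduction, the eigenvalues of crystalline Frobenius on $H^d$ have weight $d>0$ [KM], so there are no invariants. ∎
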